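\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ind}{\mathbf{1}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\gG}{\Gamma}

\begin{document}

\title[No vertices for the limit shape]{Legendre duality, big jumps and the absence of corners for the limit shape of first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In first-passage percolation on $\bbZ^d$ with IID weights, large balls approach a deterministic convex shape. Two long-standing conjectures say that this shape has a differentiable boundary when $d=2$, and that it is never a polytope.

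We prove both for every non constant weight distribution that has an exponential moment and a subcritical mass at zero. They follow from one result: in every dimension the limit shape has no vertex.

The proof adapts the mechanism by which disorder removes the big-jump regime of pinning models. A vertex is a flat piece of the dual shape. At the edge of such a piece a macroscopic sideways jump has a negligible excess cost, so a path can collect the favorable regions of the environment. This yields a smoothing inequality, which turns out to be incompatible with the known rate of convergence to the time constant.
\end{abstract}

\maketitle

\section{Introduction: the model and the results}

\subsection{Limit shapes, disorder and flat pieces of Legendre transforms}
\label{sec:intro}

First-passage percolation was proposed by Hammersley and Welsh \cite{HW} to describe a fluid that spreads in a porous medium. It is also the basic model of a random metric, and of the ground state of a line in a disordered material; see \cite{ADH,Kesten}. Two facts frame the subject.

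\begin{itemize}
\item By subadditivity, large balls have a deterministic, convex and symmetric limit shape \cite{CD}.
\item Subadditivity gives no regularity. Constant weights produce the $\ell^1$ ball, and stationary ergodic weights can produce any symmetric convex body \cite{HM}. Any smoothness of the shape has to be a consequence of the mixing properties of the disorder.
\end{itemize}

This paper connects two lines of research.

\begin{enumerate}
\item \emph{Regularity of the limit shape.} For IID non constant weights the planar shape is expected to be differentiable, and the shape is expected not to be a polytope in any dimension. Both problems are discussed at length in \cite{ADH}. Some laws with a large atom at the bottom of their support are better understood. For them the planar shape has a flat edge \cite{DL,Marchand}, and Auffinger and Damron \cite{AD} proved differentiability at the two ends of this edge, so these shapes are not polygons. The first non polygonal examples are due to Damron and Hochman \cite{DHo}. Continuous laws whose shape has more than any given number of sides appear in \cite{DHo,DEP}. Bakhtin and Dow \cite{BD} proved differentiability for models in continuous space, using deformations of space that a lattice does not allow. Finally, we recall a 2026 preprint of OpenAI that announces planar differentiability for Gamma weights and strict convexity for exponential weights. We quote it from memory and have not been able to consult it. We use nothing from it, and claim no priority for those planar cases.

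\item \emph{Rounding of singularities by disorder.} In low dimension quenched disorder suppresses first order transitions \cite{AW}. For pinning models this is expressed by the smoothing inequality of Giacomin and Toninelli \cite{GT}, whose proof lets the polymer visit only rare favorable stretches of the environment (see also \cite{BG}). Giacomin and Havret \cite{GH} read this result through the Legendre transform. A corner of the free energy is an affine piece of the free energy at fixed contact density. On that piece the polymer makes one macroscopic excursion, the \emph{big jump}, at subextensive cost. Disorder removes the corner, the affine piece and the big jump together.
\end{enumerate}

We apply the idea of \cite{GH} to the problem in (1). A corner of the limit shape is a flat piece of the dual shape, and it comes with big jumps of subextensive cost. We show that disorder cannot coexist with this picture.

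\subsection{The model}
Let $d\ge 2$. The nearest neighbor edges of $\bbZ^d$ carry IID non negative weights $(t_e)$. We assume throughout that
\begin{equation}
\label{eq:hyp}
\begin{gathered}
\bbE\left[e^{\alpha t_e}\right]<\infty \ \text{ for some } \alpha>0,\qquad \bbP(t_e=0)<p_c(d),\\
t_e \text{ is not a.s. constant,}
\end{gathered}
\end{equation}
where $p_c(d)$ is the threshold of bond percolation. The passage time $T(\gamma)$ of a path $\gamma$ is the sum of the weights of its edges, and $T(x,y)$ is the infimum of $T(\gamma)$ over the paths from $x$ to $y$. The \emph{time constant}
\begin{equation}
\mu(x)\,:=\,\lim_{n\to\infty}\frac 1n\,\bbE\, T(0,\lfloor nx\rfloor)
\end{equation}
is a norm on $\bbR^d$, and the \emph{limit shape} is $\cB:=\{x:\mu(x)\le 1\}$. The second condition in \eqref{eq:hyp} is exactly what makes $\cB$ bounded \cite{Kesten}.

The Legendre transform of $\mu$ vanishes on the dual shape
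\[
\cB^*\,:=\,\{\gl\in\bbR^d:\ \gl\cdot x\le\mu(x)\text{ for every }x\}
\]
and is infinite elsewhere, so that $\mu(x)=\max_{\gl\in\cB^*}\gl\cdot x$. For $v\neq 0$ the set of optimizers
\begin{equation}
H(v)\,:=\,\{\gl\in\cB^*:\ \gl\cdot v=\mu(v)\}
\end{equation}
is a compact convex set of dimension at most $d-1$. It reduces to a point if and only if $\mu$ is differentiable at $v$. If it has dimension $d-1$, we say that $v/\mu(v)$ is a \emph{vertex} of $\cB$. Equivalently, the normal cone of $\cB$ at that point has non empty interior. In the plane, vertices and corners are the same thing.

\subsection{Results}

\begin{theorem}
\label{th:main}
Assume \eqref{eq:hyp}. For every $d\ge2$ and every $v\neq0$ we have $\dim H(v)\le d-2$. That is, $\cB$ has no vertex.
\end{theorem}

The two conjectures are consequences of this statement.

\begin{theorem}
\label{th:cons}
Assume \eqref{eq:hyp}.
\begin{enumerate}
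\item If $d=2$, then $\mu$ is $C^1$ on $\bbR^2\setminus\{0\}$. Hence the boundary of $\cB$ is a $C^1$ curve and $\cB^*$ is strictly convex.
\item For every $d\ge 2$, the set of extreme points of $\cB$ has no isolated point and is uncountable. In particular $\cB$ is not a polytope.
\end{enumerate}
\end{theorem}

We add some comments on the scope of these results.

\begin{enumerate}
\item The law of the weights may be discrete, continuous or singular. Exponential, uniform and two-valued weights are all covered, subject to the condition at zero.
\item Several planar results were conditional on the shape. Damron and Hanson \cite{DHa} assume differentiability to exclude bigeodesics with an end in a prescribed direction. Hoffman \cite{Hoffman} bounds from below the number of ends of the tree of geodesics, and the number of coexisting species in competition models, by the number of sides of $\cB$. For continuous laws that satisfy \eqref{eq:hyp}, the shape is now known to be differentiable and to have infinitely many sides.
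\item For $d\ge 3$ we do not prove differentiability, because ridges, where $1\le\dim H(v)\le d-2$, are not excluded. We do not prove strict convexity of $\cB$ either. Under \eqref{eq:hyp} alone it is false \cite{DL}.
\end{enumerate}

\begin{rem}
\rm Periodic metrics offer a deterministic parallel. Their stable norm is differentiable in irrational directions in the plane \cite{Bangert}. In higher dimension it has no vertex in totally irrational directions, though it may have ridges there \cite{BIK}. In rational directions vertices do occur, because a thin tube can contain an optimal path. In our setting the disorder rules this out in every direction, see Proposition~\ref{th:positive}.
\end{rem}

\subsubsection{Organization of the paper}
\begin{itemize}[leftmargin=5.5mm]
\item Section~\ref{sec:main} introduces the price of confining a path to a tube, states four propositions about it, and deduces Theorems~\ref{th:main} and \ref{th:cons}.
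\item Section~\ref{sec:smooth} constructs the big jumps and proves the smoothing inequality.
\item Section~\ref{sec:positive} bounds the price of confinement from below.
\item Section~\ref{sec:paths} shows that at a vertex optimal paths use only a small part of a wide tube.
\item Section~\ref{sec:exist} deals with the existence and the decay of the price of confinement.
\item Appendix~\ref{sec:app} contains three routine estimates.
\end{itemize}

\section{The dual viewpoint and the role of tubes}
\label{sec:main}

We write $|x|$ for the supremum norm. Here are the known facts that we use. The first three hold under \eqref{eq:hyp}.

\begin{enumerate}[label={({\bfseries P\arabic*})}]
\item\label{P:basic} The norm $\mu$ is invariant under the symmetries of $\bbZ^d$ that fix the origin, and $\bbE\,T(x,y)\ge\mu(y-x)$ for $x,y\in\bbZ^d$ \cite[Ch.~2]{ADH}.
\item\label{P:conc} (Talagrand \cite{Tal}; see \cite[Ch.~3]{ADH}.) There are $C,c>0$ such that, for $x\in\bbZ^d\setminus\{0\}$ and $0\le s\le c|x|^{1/2}$,
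\[
\bbP\left(|T(0,x)-\bbE\,T(0,x)|\ge s|x|^{1/2}\right)\,\le\, Ce^{-cs^2}.
\]
\item\label{P:rate} (Alexander \cite{Alex}.) There is $C$ such that $\bbE\,T(0,x)\le\mu(x)+C|x|^{1/2}\log|x|$ for $x\in\bbZ^d$ with $|x|\ge2$.
\item\label{P:convex} (\cite[\S1.4 and \S1.7]{Sch}.) Let $A\subset\bbR^d$ be non empty, compact and convex. Set $h_A(x):=\max_{\gl\in A}\gl\cdot x$, and let $A_w$ be the set of maximizers for $x=w$. Then, uniformly for $y$ in bounded sets,
\[
\lim_{N\to\infty}\big(h_A(Nw+y)-Nh_A(w)\big)\,=\,h_{A_w}(y).
\]
A point $\gl\in A$ is \emph{exposed} if $A_w=\{\gl\}$ for some $w$. The set $A$ is the closed convex hull of its exposed points.
\end{enumerate}

We argue by contradiction. \emph{From now on we fix $v$ such that $H:=H(v)$ has dimension $d-1$.} By symmetry and homogeneity we may assume that $v_1=|v|=1$. The letter $C$ denotes constants that depend only on $d$, on $v$ and on the law of the weights.

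\subsection{The price of confinement}
\label{sec:tubes}
The transversal part of $x\in\bbR^d$ is $u(x):=x-x_1v$. Note that $|u(x)|\le 2|x|$. For a real number $W\ge2$ and an offset $b\in\bbR^d$ with $b_1=0$, we consider the \emph{tube}
\[
\gG\,=\,\gG(b,W)\,:=\,\{x\in\bbZ^d:\ |u(x)-b|\le W\}
\]
and its \emph{sections} $\gG_s:=\{x\in\gG: x_1=s\}$, $s\in\bbZ$. The edges of $\gG$ are those with both ends in $\gG$. Lattice translations act by $\gG(b,W)+z=\gG(b+u(z),W)$. Hence for all $b$, $b'$ and $s$
\begin{equation}
\label{eq:translate}
\text{there is $z\in\bbZ^d$ with $z_1=s$ and }\ \gG(b',W)+z\,\subset\,\gG(b,W+1).
\end{equation}

Let $p_s\in\gG_s$ be obtained by rounding down the coordinates of $b+sv$. Sections are lattice boxes, and $p_s$ is joined to $p_{s+1}$ by at most $d$ edges of $\gG$. So for all $x,y\in\gG$ we can fix a self-avoiding path in $\gG$ from $x$ to $y$ with at most $C(|x_1-y_1|+W)$ edges. We call it the \emph{standard path}.

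For $\gl\in H$ and a path $\gamma$ from $x$ to $y$, the \emph{excess} of $\gamma$ is
\begin{equation}
\cE^\gl(\gamma)\,:=\,T(\gamma)-\gl\cdot(y-x).
\end{equation}
It is additive under concatenation. We denote by $\cE^\gl(x,y)$ its infimum over all paths from $x$ to $y$, and by $\cE^\gl_\gG(x,y)$ its infimum over those that stay in $\gG$. The latter is a.s. a minimum. Indeed, infinitely often in both directions, all the edges between two consecutive sections weigh more than a fixed positive constant. By \ref{P:basic} and $\gl\in\cB^*$,
\begin{equation}
\label{eq:nogain}
\bbE\,\cE^\gl(x,y)\,\ge\,0\qquad\text{for all deterministic }x,y\in\bbZ^d.
\end{equation}

For $s\le t$ and $n\ge1$ we introduce the excess between two sections and the largest \emph{gain} available in a piece of tube:
\begin{align}
X^\gl(\gG;s,t)\,&:=\,\min\left\{\cE^\gl_\gG(x,y):\ x\in\gG_s,\ y\in\gG_t\right\},\\
G^\gl(\gG;n)\,&:=\,\max\left\{-\cE^\gl_\gG(x,y):\ x,y\in\gG,\ 0\le x_1,y_1\le n\right\}.
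\end{align}
Taking $x=y$ shows that $G^\gl\ge0$.

\begin{proposition}
\label{th:eps}
For $W\ge2$ and $\gl\in H$ the limit
\begin{equation}
\gep(W)\,:=\,\lim_{n\to\infty}\frac1n\,\inf_b\,\bbE\,X^\gl(\gG(b,W);0,n)
\end{equation}
exists in $[0,\infty)$. It does not depend on $\gl$ and is non increasing in $W$. Moreover:
\begin{enumerate}
\item $\bbE\,X^\gl(\gG(b,W+1);s,t)\le(t-s)\,\gep(W)$ for every $b$ and $s\le t$;
\item $n\,\gep(W)\le\sup_b\bbE\,X^\gl(\gG(b,W);0,n)+CW$ for every $n\ge1$;
\item $\gep(W)\le W^{-1/3}$ for $W$ large.
\end{enumerate}
\end{proposition}

Thus $\gep(W)$ is the difference between the time constant of the tube and that of the lattice. Time constants of tubes are classical objects, see \cite{GK}.

\subsection{What a vertex implies}
The next statement plays the role of the smoothing inequality of \cite{GT}.

\begin{proposition}
\label{th:smooth}
Let $\gl$ be an exposed point of $H$ and let $\eta>0$. There are $c>0$ and $W_0$ such that, for $W\ge W_0$, $1\le n\le e^{cW}$ and every $b$,
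\begin{equation}
\label{eq:smooth}
\bbE\,G^\gl(\gG(b,W);n)\,\le\,2n\,\gep(W)+\eta W.
\end{equation}
\end{proposition}

With $CW$ in place of $\eta W$ this would be of no use. What matters is that a path can enter and leave the tube at any point for a cost $o(W)$. The same construction gives a lower bound on $\gep(W)$, and this is where we use that the weights are not constant.

\begin{proposition}
\label{th:positive}
For every $c>0$ we have $\gep(W)\ge e^{-cW}$ for $W$ large.
\end{proposition}

At a vertex every sideways displacement has a cost proportional to its size, unless a gain compensates for it. By \eqref{eq:smooth} the gains are too small to do so. Hence widening a tube brings almost no benefit.

\begin{proposition}
\label{th:compare}
There is a constant $C_*$ with the following property. For every $K\ge2$ there is $W_K$ such that, for $W\ge W_K$,
\begin{equation}
\label{eq:compare}
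\gep(W)\,\le\,C_*(\log K)\,\gep(KW).
\end{equation}
\end{proposition}

\subsection{The limit shape: proof of Theorems~\ref{th:main} and \ref{th:cons}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $K\ge2$ such that $C_*\log K<K^{1/3}$. Then choose $W\ge W_K$ so large that $\gep(W)>0$, which is possible by Proposition~\ref{th:positive}. We iterate \eqref{eq:compare} and apply Proposition~\ref{th:eps}(3). For $j$ large this gives
\[
0\,<\,\gep(W)\,\le\,(C_*\log K)^j\,\gep(K^jW)\,\le\,W^{-1/3}\left(\frac{C_*\log K}{K^{1/3}}\right)^j.
\]
The right-hand side vanishes as $j\to\infty$. So no $v$ has $\dim H(v)=d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cons}]
If $d=2$, every $H(v)$ is a point. So $\mu$ is differentiable away from the origin, and therefore $C^1$ by convexity. A segment in the boundary of $\cB^*$ would be contained in some $H(v)$, so there is none. This proves (1).

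For (2), suppose that $x$ is isolated among the extreme points of $\cB$. Let $\cB'$ be the convex hull of the closure of the set of the other extreme points. It is a compact subset of $\cB$, and it does not contain $x$ because $x$ is extreme. The set of $\gl$ with $\gl\cdot x>h_{\cB'}(\gl)$ is therefore open and non empty. Since $\cB$ is the convex hull of $\cB'\cup\{x\}$, this set lies in the normal cone of $\cB$ at $x$. So $x$ is a vertex, which is impossible. Finally, the extreme points form a non empty $G_\delta$ set. Having no isolated point, this set is uncountable by Baire's theorem.
\end{proof}

\section{Big jumps and favorable stretches: proof of Proposition~\ref{th:smooth}}
\label{sec:smooth}

We first identify the big jump. It is a displacement whose asymptotic excess remains negligible when its two ends are moved across the width of a tube.

\begin{lemma}
\label{th:jump}
Let $\gl$ be an exposed point of $H$ and let $\eta>0$. There is $\zeta\in\bbR^d$ with $|u(\zeta)|\ge4$ such that
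\begin{equation}
\label{eq:jump}
\mu(\zeta+y)\,\le\,\gl\cdot(\zeta+y)+\eta\qquad\text{for every }|y|\le3.
\end{equation}
\end{lemma}

\begin{proof}
Take $w$ with $H_w=\{\gl\}$. The scalar product with $v$ is constant on $H$, so we can replace $w$ by $u(w)$. Then $w=u(w)\ne0$, because $H$ is not a point. By \ref{P:convex} applied to $H$, there is $M\ge4/|w|$ such that
\[
h_H(Mw+y)\,\le\,\gl\cdot(Mw+y)+\eta/2\qquad\text{for }|y|\le3.
\]
Now apply \ref{P:convex} to $\cB^*$, recalling that $h_{\cB^*}=\mu$ and $\cB^*_v=H$. For $N$ large,
\[
\mu(Nv+Mw+y)\,\le\,N\mu(v)+h_H(Mw+y)+\eta/2\qquad\text{for }|y|\le3.
\]
Since $\mu(v)=\gl\cdot v$, the vector $\zeta:=Nv+Mw$ has the required properties.
\end{proof}

In the random environment the cost of a jump contains an error term. For $p\in\bbZ^d$ and $r>0$ we set
\begin{equation}
\label{eq:D}
D_r(p)\,:=\,\max\left\{\big(T(x,y)-\mu(y-x)\big)_+:\ |x-p|\le r,\ |y-p|\le r\right\},
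\end{equation}
where $x,y\in\bbZ^d$. This is a non decreasing function of the weights.

\begin{lemma}
\label{th:harvest}
Let $\gl$ be an exposed point of $H$ and let $\eta>0$. There is $R$ such that the following holds for every tube $\gG=\gG(b,W)$ and every $n\ge1$. Let $(x,y)$ be a random pair of sites of $\gG$, with $0\le x_1,y_1\le n$, that is a function of the weights of the edges of $\gG$. Then, with $D:=D_{RW}$,
\begin{equation}
\label{eq:harvest}
\bbE\left[-\cE^\gl_\gG(x,y)\right]\,\le\,2n\,\gep(W)+4\eta W+\bbE\big[D(p_0)+D(x)+D(y)+D(p_n)\big].
\end{equation}
\end{lemma}

\begin{proof}
Take $\zeta$ from Lemma~\ref{th:jump} and $z\in\bbZ^d$ with $|z-W\zeta|\le1/2$. Set $R:=2|\zeta|+4$ and
\[
\gG^\pm\,:=\,\gG(b,W+1)\pm z,\qquad o^-\,:=\,p_0-2z,\qquad o^+\,:=\,p_n+2z.
\]
Since $|u(z)|\ge4W-1>2W+1$, the tubes $\gG^-$ and $\gG^+$ are disjoint from $\gG$.

We build a path from $o^-$ to $o^+$ that travels in $\gG^-$ until it is level with $x$, uses $\gG$ from $x$ to $y$, and then travels in $\gG^+$. Let $(x',x'')$ and $(y',y'')$ be minimizing pairs for
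\[
X^-\,:=\,X^\gl(\gG^-;-z_1,\,x_1-z_1)\quad\text{ and }\quad X^+\,:=\,X^\gl(\gG^+;y_1+z_1,\,n+z_1).
\]
The path visits $o^-,x',x'',x,y,y',y'',o^+$ in this order. It makes four jumps:
\[
o^-\to x',\qquad x''\to x,\qquad y\to y',\qquad y''\to o^+.
\]
Each of the four displacements equals $z$ plus the difference between a site of $\gG$ and a site of $\gG(b,W+1)$ with the same first coordinate, in one order or the other. That difference has norm at most $2W+1$. So each displacement has the form $W(\zeta+\xi)$ with $|\xi|\le3$, and by \eqref{eq:jump} its time constant exceeds its scalar product with $\gl$ by at most $\eta W$.

The ends of the four jumps are within distance $RW$ of $p_0$, $x$, $y$ and $p_n$ respectively. The triangle inequality thus gives
\begin{equation}
\label{eq:concat}
\cE^\gl(o^-,o^+)\,\le\,X^-+\cE^\gl_\gG(x,y)+X^++4\eta W+D(p_0)+D(x)+D(y)+D(p_n).
\end{equation}
The sites $o^\pm$ are deterministic, so the left-hand side has non negative mean by \eqref{eq:nogain}. The pair $(x,y)$ is independent of the weights in $\gG^\pm$. Conditioning on it and using Proposition~\ref{th:eps}(1), we find
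\[
\bbE\left[X^-+X^+\right]\,\le\,\gep(W)\,\bbE\left[x_1+n-y_1\right]\,\le\,2n\,\gep(W).
\]
Taking expectations in \eqref{eq:concat} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:smooth}]
Apply Lemma~\ref{th:harvest}, with $\eta/8$ in place of $\eta$, to a pair that achieves $G^\gl(\gG;n)$, ties being broken by a deterministic rule. The sites $p_0,x,y,p_n$ belong to the set $A$ of sites of $\gG$ with first coordinate in $[0,n]$. This set has at most $(n+1)(2W+1)^{d-1}$ elements. By Lemma~\ref{th:local}(2), if $c$ is small, $W$ is large and $n\le e^{cW}$, then $\bbE\max_{p\in A}D(p)\le\eta W/8$. Now \eqref{eq:smooth} follows from \eqref{eq:harvest}.
\end{proof}

\section{Disorder makes confinement costly: proof of Proposition~\ref{th:positive}}
\label{sec:positive}

Let $t_*$ be the infimum of the support of $t_e$. We first show that gains are possible.

\begin{lemma}
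\label{th:outside}
There is an exposed point $\gl$ of $H$ with $|\gl|>t_*$.
\end{lemma}

\begin{proof}
If not, \ref{P:convex} gives $H\subset[-t_*,t_*]^d$. A path from $0$ to $x$ has at least $\sum_i|x_i|$ edges, so $\mu(v)\ge t_*\sum_i|v_i|$. For $\gl\in H$ we then have
\[
t_*\sum_i|v_i|\,\le\,\mu(v)\,=\,\gl\cdot v\,\le\,t_*\sum_i|v_i|.
\]
Hence $\gl_i=t_*\,\mathrm{sign}(v_i)$ whenever $v_i\neq0$. Since $\dim H=d-1$, only one coordinate of $v$ is non zero. So $v$ is the first coordinate vector $\mathbf e_1$, and $\mu(\mathbf e_1)=t_*$. This contradicts Lemma~\ref{th:axis}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:positive}]
Take $\gl$ as in Lemma~\ref{th:outside}. There are a signed coordinate vector $\mathbf f$ and $\delta>0$ with $\gl\cdot\mathbf f=t_*+2\delta$. We have $q:=\bbP(t_e\le t_*+\delta)>0$. Fix $\rho\in(0,1/4)$. For $W$ large we set
\[
r\,:=\,\lceil\rho W\rceil,\qquad J\,:=\,\lceil q^{-r}\rceil,\qquad n\,:=\,3Jr,\qquad\gG\,:=\,\gG(0,W).
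\]
For $j=1,\dots,J$ let $\sigma_j$ be the straight path from $a_j:=p_{(3j-2)r}$ to $a_j+r\mathbf f$. These paths are disjoint and their sites have first coordinate in $[0,n]$. They lie in $\gG$ because $|u(\mathbf f)|\le1$.

Let $F_j$ be the event that all the edges of $\sigma_j$ weigh at most $t_*+\delta$. It has probability $q^r$, and on it $\cE^\gl(\sigma_j)\le-\delta r$. Let $x$ and $y$ be the initial and final sites of the first $\sigma_j$ for which $F_j$ occurs. If there is none, set $x=y=p_0$. At least one $F_j$ occurs with probability $1-(1-q^r)^J\ge1/2$, so
\begin{equation}
\label{eq:planted}
\bbE\left[-\cE^\gl_\gG(x,y)\right]\,\ge\,\delta\rho W/2.
\end{equation}

We now apply Lemma~\ref{th:harvest} with $\eta:=\delta\rho/48$. The event $F_j$ is decreasing and $D(a_j)$ is non decreasing in the weights. By the Harris inequality, translation invariance and $Jq^r\le2$,
\[
\bbE\,D(x)\,\le\,\bbE\,D(p_0)+\sum_{j=1}^J\bbE\left[D(a_j)\ind_{F_j}\right]\,\le\,3\,\bbE\,D(0).
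\]
The same bound holds for $\bbE\,D(y)$. By Lemma~\ref{th:local}(2), $\bbE\,D(0)\le\eta W$ for $W$ large. So \eqref{eq:harvest} and \eqref{eq:planted} give
\[
\delta\rho W/2\,\le\,2n\,\gep(W)+12\eta W\,=\,2n\,\gep(W)+\delta\rho W/4.
\]
For $W$ large we have $n\le12\rho W q^{-\rho W-1}$, and therefore $\gep(W)\ge(\delta/96)\,q^{\rho W+1}$. Since $\delta$ and $q$ do not depend on $\rho$, and $\rho$ is arbitrarily small, the claim follows.
\end{proof}

\section{Path properties at a vertex: proof of Proposition~\ref{th:compare}}
\label{sec:paths}

By \ref{P:convex} we can fix affinely independent exposed points $\gl^1,\dots,\gl^d$ of $H$. Let $\gl^0\in H$ be their average. The vectors $\gl^i-\gl^0$ span the orthogonal complement of $v$ and sum to zero. So $\max_i(\gl^i-\gl^0)\cdot x$ depends only on $u(x)$, and it is positive when $u(x)\ne0$. By homogeneity there is $\kappa\in(0,1]$ such that
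\begin{equation}
\label{eq:kappa}
\max_{1\le i\le d}\,(\gl^i-\gl^0)\cdot x\,\ge\,\kappa\,|u(x)|\qquad\text{for every }x\in\bbR^d.
\end{equation}
In this section $\cE:=\cE^{\gl^0}$. We fix $K\ge2$ and take $W$ large, depending on $K$. The constants $C$ do not depend on $K$.

For $s<t$, a \emph{crossing} of $(s,t)$ is a path that starts at a site with first coordinate $s$, ends at a site with first coordinate $t$, and has all its other sites strictly in between. For $s=t$ it is a single site with first coordinate $s$. A path from first coordinate $s$ to first coordinate $t$ contains a crossing of $(s',t')$ whenever $s\le s'\le t'\le t$. Indeed it suffices to stop it at its first visit to level $t'$, and to start it at its last previous visit to level $s'$.

We call a crossing \emph{regular} if each of its subpaths $\sigma$ satisfies $\cE(\sigma)\le W$. Let $S(\gG;s,t)$ be the event that the tube $\gG$ contains a regular crossing of $(s,t)$. We use two properties of this event:
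\begin{itemize}
\item it depends only on the edges whose midpoint has first coordinate in $(s,t)$;
\item it implies $S(\gG';s',t')$ if $\gG'\supset\gG$ and $[s',t']\subset[s,t]$.
\end{itemize}

\subsection{An optimal path in a wide tube stays in a narrow one}
Set
\begin{equation}
\label{eq:N}
\theta\,:=\,\frac{\kappa}{16(6d+1)},\qquad N\,:=\,\left\lfloor\frac{\theta W}{\gep(KW)}\right\rfloor.
\end{equation}
By Propositions~\ref{th:eps}(3) and \ref{th:positive}, $N\to\infty$ and $\log N=o(W)$ as $W\to\infty$.

\begin{lemma}
\label{th:narrow}
For $W$ large there is an offset $b$ such that
\[
\bbP\big(S(\gG(b,W/2);0,N)\big)\,\ge\,\frac1{2\,(7K)^{d-1}}.
\]
\end{lemma}

\begin{proof}
Consider the wide tube $\gG:=\gG(0,KW+1)$ and the variables
\[
X\,:=\,X^{\gl^0}(\gG;0,N),\qquad G\,:=\,\max_{1\le i\le d}G^{\gl^i}(\gG;N),\qquad Y\,:=\,X+3G.
\]
Proposition~\ref{th:eps}(1) gives $\bbE X\le\theta W$. Apply Proposition~\ref{th:smooth} to each $\gl^i$, with width $KW+1$ and $\eta:=\kappa/(48d(K+1))$. Since $\gep(KW+1)\le\gep(KW)$, we get $\bbE\,G\le2d\theta W+\kappa W/48$ for $W$ large. Hence
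\begin{equation}
\label{eq:EY}
\bbE\,Y\,\le\,(6d+1)\theta W+\kappa W/16\,=\,\kappa W/8.
\end{equation}

Let $\sigma$ be any path in $\gG$ from $x$ to $y$, with $0\le x_1,y_1\le N$. By the definition of $G$ we have $T(\sigma)\ge\gl^i\cdot(y-x)-G$ for every $i$. So \eqref{eq:kappa} yields
\begin{equation}
\label{eq:lateral}
\cE(\sigma)\,\ge\,\kappa\,|u(y-x)|-G\,\ge\,-G.
\end{equation}
In particular $X\ge-G$, so $Y\ge0$. By \eqref{eq:EY} and the Markov inequality, $\bbP(Y\le\kappa W/4)\ge1/2$.

Let $\gamma$ be a path that achieves $X$, and let $\gamma'$ be a crossing of $(0,N)$ contained in $\gamma$. Take any subpath $\sigma$ of $\gamma'$, say from $x$ to $y$. The bound \eqref{eq:lateral} applies to $\sigma$ and to the two parts of $\gamma$ that precede and follow it. Therefore
\[
\cE(\sigma)\,\le\,X+2G\,\le\,Y\qquad\text{and}\qquad\kappa\,|u(y-x)|\,\le\,\cE(\sigma)+G\,\le\,Y.
\]
On the event $\{Y\le\kappa W/4\}$ the crossing $\gamma'$ is thus regular, and $u$ varies by at most $W/4$ along it. So $\gamma'$ lies in $\gG(b,W/2)$ for some offset $b\in(W/2)\bbZ^d$ with $|b|\le(K+1)W$. There are at most $(4K+5)^{d-1}\le(7K)^{d-1}$ such offsets, and a union bound concludes the proof.
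\end{proof}

\subsection{From one narrow tube to all of them}
Let $M$ be the smallest integer with $2^M\ge2(7K)^{d-1}$, so that $M\le C\log K$. Set $n:=\lfloor N/M\rfloor$. The event in Lemma~\ref{th:narrow} implies the $M$ independent events
\[
S(\gG(b,W/2);kn,(k+1)n),\qquad k=0,\dots,M-1.
\]
The product of their probabilities is at least $2^{-M}$, so one of them has probability at least $1/2$. We translate it by means of \eqref{eq:translate} and use $W/2+1\le W$. This shows that
\begin{equation}
\label{eq:half}
\bbP\big(S(\gG(b,W);s,t)\big)\,\ge\,\frac12\qquad\text{for every }b\text{ and }0\le t-s\le n.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{th:compare}]
It remains to turn \eqref{eq:half} into a bound on an expectation. We do so by restarting whenever a regular crossing cannot be continued.

Fix $b$ and write $\gG:=\gG(b,W)$. Set $s_0:=0$. If $s_k\le n$, let $s_{k+1}$ be the smallest $t\in(s_k,n]$ for which $S(\gG;s_k,t)$ fails, and let $s_{k+1}:=n+1$ if there is no such $t$. Let $I$ be the index for which $s_I=n+1$.

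For $s\le n$, the event $\{s_k=s\}$ depends only on the edges whose midpoint has first coordinate less than $s$. It is therefore independent of $S(\gG;s,n)$. If both events occur, then $I=k+1$. By \eqref{eq:half} we get $\bbP(I>k)\le2^{-k}$, and so $\bbE[I^2]\le6$.

For each $k<I$ the tube contains a regular crossing of $(s_k,s_{k+1}-1)$, whose excess is at most $W$. We join the end of each of these crossings to the start of the next one by a standard path. Such a junction has excess at most $Z+CW$, where $Z=Z(\gG,n)$ is defined in Lemma~\ref{th:Z}. The resulting path goes from $\gG_0$ to $\gG_n$, so
\[
X^{\gl^0}(\gG;0,n)\,\le\,I\,(Z+CW).
\]
For $W$ large we have $n\le e^W$. The Cauchy--Schwarz inequality and Lemma~\ref{th:Z} then give $\bbE\,X^{\gl^0}(\gG;0,n)\le CW$, uniformly in $b$. By Proposition~\ref{th:eps}(2), $\gep(W)\le CW/n$. Finally \eqref{eq:N} shows that $n\ge\theta W/(4M\gep(KW))$ for $W$ large. Hence
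\[
\gep(W)\,\le\,CM\,\gep(KW)\,\le\,C_*(\log K)\,\gep(KW),
\]
with $C_*$ independent of $K$.
\end{proof}

\section{On the time constant of a tube: proof of Proposition~\ref{th:eps}}
\label{sec:exist}

This section does not use Sections~\ref{sec:smooth}--\ref{sec:paths}. Write
\[
f(n)\,:=\,\inf_b\,\bbE\,X^\gl(\gG(b,W);0,n).
\]
Non negativity of the weights and the standard paths show that $|f(n)|\le C(n+W)$.

\subsection{Existence and the first two bounds}
A path from $\gG_0$ to $\gG_{n+m}$ visits $\gG_n$. Splitting it there gives
\[
X^\gl(\gG;0,n+m)\,\ge\,X^\gl(\gG;0,n)+X^\gl(\gG;n,n+m).
\]
A lattice translation only changes the offset, so $f$ is superadditive. By Fekete's lemma $\gep(W)=\lim_nf(n)/n$ exists, and
\begin{equation}
\label{eq:fekete}
f(n)\,\le\,n\,\gep(W)\qquad\text{for every }n\ge1.
\end{equation}
For $x\in\gG_0$ and $y\in\gG_n$ we have $|\gl\cdot(y-x)-n\mu(v)|\le CW$, so the limit does not depend on $\gl$. Enlarging the tube can only decrease $X^\gl$, so $\gep(\cdot)$ is non increasing.

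Let $Z_s$ be the largest passage time of a standard path between two sites of $\gG_s$. Lemma~\ref{th:Z} and translation invariance give $\bbE Z_s\le CW$. Joining $p_0$ and $p_n$ to the ends of a minimizing path, we see that
\[
\cE^\gl(p_0,p_n)\,\le\,X^\gl(\gG;0,n)+Z_0+Z_n+CW.
\]
By \eqref{eq:nogain}, $f(n)\ge-CW$, and so $\gep(W)\ge0$.

Part (1) is trivial for $s=t$. For $s<t$, \eqref{eq:translate} shows that
\[
\bbE\,X^\gl(\gG(b,W+1);s,t)\,\le\,\bbE\,X^\gl(\gG(b',W);0,t-s)\qquad\text{for every }b'.
\]
Take the infimum over $b'$ and use \eqref{eq:fekete}.

For part (2) we join minimizing paths by standard paths, which gives
\[
X^\gl(\gG;0,kn)\,\le\,\sum_{j=0}^{k-1}X^\gl(\gG;jn,(j+1)n)+\sum_{j=1}^{k-1}(Z_{jn}+CW).
\]
Take expectations, divide by $k$ and let $k\to\infty$.

\subsection{Polynomial decay}
Let $\gG:=\gG(0,W)$ and $m:=\lfloor aW\rfloor$, where $a>0$ is a small constant. Consider $x:=p_{jm}$ and $y:=p_{(j+1)m}$. Then $|y-x-mv|\le1$, so $\mu(y-x)\le\gl\cdot(y-x)+C$.

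For $W$ large, the box of radius $\lfloor W/3\rfloor$ centered at $x$ is contained in $\gG$. If $\cE^\gl_\gG(x,y)>\cE^\gl(x,y)$, then some site $x'$ on the boundary of this box satisfies $T(x,x')\le T(x,y)$. Since $\mu$ is a norm, we can choose $a$ so small that $\mu(x'-x)-\mu(y-x)\ge aW$ for all such $x'$ and all large $W$. By Lemma~\ref{th:local}(1) and a union bound, the event $\{\cE^\gl_\gG(x,y)>\cE^\gl(x,y)\}$ has exponentially small probability in $W$, uniformly in $j$. On this event we use the standard path and the Cauchy--Schwarz inequality. Together with \ref{P:rate}, this gives
\[
\bbE\,\cE^\gl_\gG(x,y)\,\le\,\bbE\,\cE^\gl(x,y)+1\,\le\,Cm^{1/2}\log m
\]
for $W$ large. Summing over $j=0,\dots,k-1$ we obtain $f(km)\le Ckm^{1/2}\log m$. Hence $\gep(W)\le Cm^{-1/2}\log m$, which implies part (3). \qed

\appendix

\section{Three routine estimates}
\label{sec:app}

Recall the definition \eqref{eq:D} of $D_r(p)$.

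\begin{lemma}
\label{th:local}
For every $R>0$ and $\eta>0$ there are $c>0$ and $W_0$ such that, for $W\ge W_0$:
\begin{enumerate}
\item $\bbP\big(|T(x,y)-\mu(y-x)|>\eta W\big)\le e^{-cW}$ whenever $|y-x|\le RW$;
\item $\bbE\max_{p\in A}D_{RW}(p)\le\eta W$ for every $A\subset\bbZ^d$ with at most $e^{cW}$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a>0$ be small and suppose first that $|y-x|\le aW$. Then $\mu(y-x)\le\eta W$, so the event in (1) requires $T(x,y)>\eta W$. But $T(x,y)$ is bounded by a sum of at most $daW$ weights. The probability is therefore at most
\[
e^{-\alpha\eta W}\,\bbE\left[e^{\alpha t_e}\right]^{daW}\,\le\,e^{-\alpha\eta W/2}.
\]
If $aW\le|y-x|\le RW$, then \ref{P:basic} and \ref{P:rate} give $|\bbE\,T(x,y)-\mu(y-x)|\le\eta W/2$ for $W$ large. We conclude by \ref{P:conc}, with $s$ equal to a small multiple of $W^{1/2}$.

For (2), let $c_1$ be the constant given by (1) for the parameters $2R$ and $\eta/2$. The maximum involves at most $e^{cW}(2RW+1)^{2d}$ pairs of sites, and for each of them $\bbE[T(x,y)^2]\le CR^2W^2$. By the Cauchy--Schwarz inequality,
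\[
\bbE\max_{p\in A}D_{RW}(p)\,\le\,\frac{\eta W}2+e^{cW}(2RW+1)^{2d}\,CRW\,e^{-c_1W/2}.
\]
It suffices to take $c\le c_1/4$.
\end{proof}

\begin{lemma}
\label{th:Z}
For a tube $\gG=\gG(b,W)$, let $Z(\gG,n)$ be the largest passage time of a standard path between two sites $x,y\in\gG$ with $0\le x_1,y_1\le n$ and $|x_1-y_1|\le1$. If $n\le e^W$, then $\bbE[Z(\gG,n)^2]\le CW^2$.
\end{lemma}

\begin{proof}
There are at most $e^{CW}$ such paths, and each has at most $CW$ edges. The exponential Markov inequality and a union bound give $\bbP(Z(\gG,n)>s)\le e^{CW-\alpha s}$ for every $s>0$. Integrating this bound proves the claim.
\end{proof}

The last estimate is well known. We include its short proof.

\begin{lemma}
\label{th:axis}
Under \eqref{eq:hyp} we have $\mu(\mathbf e_1)>t_*$.
\end{lemma}

\begin{proof}
If $t_*=0$ this holds because $\mu$ is a norm. Assume $t_*>0$. The weights are not constant, so we can fix $t'$ with $t_*<t'<\bbE\,t_e$. A sum of $n$ weights is at most $nt'$ with probability at most $e^{-cn}$, for some $c>0$.

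A self-avoiding path from $0$ to $n\mathbf e_1$ with at most $(1+a)n$ edges has at most $an$ steps different from $\mathbf e_1$. If $a>0$ is small, there are fewer than $e^{cn/2}$ such paths for $n$ large, and each has at least $n$ edges. With probability tending to one, they all have passage time larger than $nt'$. Longer paths have passage time at least $(1+a)nt_*$. Hence $\mu(\mathbf e_1)\ge\min\{t',(1+a)t_*\}>t_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. \textbf{130} (1990), 489--528.

\bibitem{Alex} K.~S.~Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997), 30--55.

\bibitem{AD} A.~Auffinger and M.~Damron, \emph{Differentiability at the edge of the percolation cone and related results in first-passage percolation}, Probab. Theory Related Fields \textbf{156} (2013), 193--227.

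\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson, \emph{50 years of first-passage percolation}, University Lecture Series \textbf{68}, Amer. Math. Soc., 2017.

\bibitem{BD} Y.~Bakhtin and D.~Dow, \emph{Differentiability of limit shapes in continuous first passage percolation models}, preprint (2024).

\bibitem{Bangert} V.~Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 49--63.

\bibitem{BG} T.~Bodineau and G.~Giacomin, \emph{On the localization transition of random copolymers near selective interfaces}, J. Stat. Phys. \textbf{117} (2004), 801--818.

\bibitem{BIK} D.~Burago, S.~Ivanov and B.~Kleiner, \emph{On the structure of the stable norm of periodic metrics}, Math. Res. Lett. \textbf{4} (1997), 791--808.

\bibitem{CD} J.~T.~Cox and R.~Durrett, \emph{Some limit theorems for percolation processes with necessary and sufficient conditions}, Ann. Probab. \textbf{9} (1981), 583--603.

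\bibitem{DHa} M.~Damron and J.~Hanson, \emph{Bigeodesics in first-passage percolation}, Comm. Math. Phys. \textbf{349} (2017), 753--776.

\bibitem{DHo} M.~Damron and M.~Hochman, \emph{Examples of nonpolygonal limit shapes in i.i.d. first-passage percolation and infinite coexistence in spatial growth models}, Ann. Appl. Probab. \textbf{23} (2013), 1074--1085.

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled, \emph{Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation}, Geom. Funct. Anal. \textbf{34} (2024), 733--797.

\bibitem{DL} R.~Durrett and T.~M.~Liggett, \emph{The shape of the limit set in Richardson's growth model}, Ann. Probab. \textbf{9} (1981), 186--193.

\bibitem{GH} G.~Giacomin and B.~Havret, \emph{Localization, big-jump regime and the effect of disorder for a class of generalized pinning models}, arXiv:2003.05140 (2020).

\bibitem{GT} G.~Giacomin and F.~L.~Toninelli, \emph{Smoothing effect of quenched disorder on polymer depinning transitions}, Comm. Math. Phys. \textbf{266} (2006), 1--16.

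\bibitem{GK} G.~Grimmett and H.~Kesten, \emph{First-passage percolation, network flows and electrical resistances}, Z. Wahrsch. Verw. Gebiete \textbf{66} (1984), 335--366.

\bibitem{HM} O.~H\"aggstr\"om and R.~Meester, \emph{Asymptotic shapes for stationary first passage percolation}, Ann. Probab. \textbf{23} (1995), 1511--1522.

\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh, \emph{First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory}, in: Bernoulli, Bayes, Laplace Anniversary Volume, Springer, 1965, 61--110.

\bibitem{Hoffman} C.~Hoffman, \emph{Geodesics in first passage percolation}, Ann. Appl. Probab. \textbf{18} (2008), 1944--1969.

\bibitem{Kesten} H.~Kesten, \emph{Aspects of first passage percolation}, in: \'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV, Lecture Notes in Math. \textbf{1180}, Springer, 1986, 125--264.

\bibitem{Marchand} R.~Marchand, \emph{Strict inequalities for the time constant in first passage percolation}, Ann. Appl. Probab. \textbf{12} (2002), 1001--1038.

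\bibitem{Sch} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{Tal} M.~Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{81} (1995), 73--205.

\end{thebibliography}

\end{document}
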